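# Integrated Lévy processes and conformal welding: universality of persistence and regular points of Burgers turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the first-passage problem for the integral of an arbitrary Lévy process is solved by a conformal welding, which plays the role of the Wiener–Hopf factorization. We use this to prove, with exact asymptotics, the universality conjecture for integrated Lévy processes in a stable domain of attraction. We also find the Hausdorff dimension of the regular points of the inviscid Burgers equation for every stable initial velocity of index $\alpha>1$.

## 1. Results

Let $L$ be a real Lévy process with $\mathbb E e^{ipL_t}=e^{-t\Psi(p)}$. Put
$$I_t=\int_0^tL_s\,ds,\qquad \xi_t=\sup_{0<s\le t}\Big(-\frac{I_s}{s}\Big).$$
Thus $\xi_t\le y$ means that a particle leaving $0$ with velocity $y+L$ stays nonnegative until time $t$. Let $e_r$ be an independent exponential time of rate $r$, with $e_0=\infty$.

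The strictly stable process $L^*$ with index $\alpha\in(0,2]$ and positivity parameter $\rho=\mathbb P(L_1^*>0)$ has exponent
$$\Psi_*(p)=|p|^\alpha e^{-i\pi\alpha(\rho-1/2)\operatorname{sgn}p}.$$
We always assume $0<\rho<1$ and set
$$\theta=\frac{1-\rho}{1+\alpha\rho},\qquad\chi=\alpha\theta .$$
Both numbers lie in $(0,1)$.

### Previous work

**Persistence.** For Brownian motion, McKean [McK] and Goldman [G] found exact formulas and the exponent $1/4$. Following Sinai [Si1], this exponent was obtained for:

- centred Lévy processes with exponential moments, up to logarithms [AD];
- centred random walks with finite variance, up to constants [DDG];
- centred random walks with $2+\delta$ moments, with exact asymptotics [DW].

Certain one-sided heavy-tailed cases are treated in [S1, DDG, V].

Profeta and Simon [PS] proved that the survival probability for $L=L^*$ is $\asymp t^{-\theta}$. (They keep the integral negative, which exchanges $\rho$ and $1-\rho$.) Berger, Béthencourt and Tardif [BBT] handle processes that cannot jump over zero. In their §1.2 they state as an open conjecture that the decay $t^{-\theta+o(1)}$ holds throughout the domain of attraction of $L^*$, and they describe the random walk version as mostly open.

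**Burgers turbulence.** Consider the entropy solution of $\partial_tu+u\partial_xu=0$ with a two-sided Lévy process as initial velocity. The Lagrangian regular points are the initial positions of the particles that have not yet entered a shock.

Their dimension is $1/2$ for Brownian data (Sinai [Si2], Bertoin [B2]) and $1/\alpha$ for stable data without positive jumps [B2]. Janicki and Woyczynski [JW] conjectured the value $1/\alpha$ in general. Simon [S2] disproved this for $\alpha$ near $1$ and conjectured the value $\rho$ instead; see also [AS, Conjecture 12]. To my knowledge, the dimension was not known for any stable process with positive jumps.

### The welding identity

Call $\psi=r+\Psi$ *admissible* if $r>0$, or if $r=0$ and $L$ is not deterministic. Define
$$\Phi(p)=\int_0^p\psi(u)\,du,\qquad \mathbb H=\{\operatorname{Im}p<0\},\qquad \Omega=\{\Phi(p)+iq:\ p\in\mathbb R,\ q>0\}.$$
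We will see that $\operatorname{Re}\Phi$ is an increasing homeomorphism of $\mathbb R$. So $\Omega$ is the region above a graph.

A *welding* of $\psi$ is a pair $(f,g)$ of functions, holomorphic on $\mathbb H$ and $\Omega$ respectively and continuous on their closures, such that
$$f(p)=g(\Phi(p))\quad(p\in\mathbb R),\qquad f(0)=0,\qquad f(-i)=-i,$$
and such that
$$F(p+iq)=\begin{cases}f(p+iq),&q\le0,\\ g(\Phi(p)+iq),&q\ge0\end{cases}$$
is a homeomorphism of $\mathbb C$ onto itself.

**Theorem 1.** *Every admissible $\psi=r+\Psi$ has a unique welding. If $r>0$, or if $r=0$ and $\xi_\infty<\infty$ a.s., then*
$$\mathbb E\,e^{-ip\,\xi_{e_r}}=\kappa\,\frac{p}{f(p)}\qquad(p\in\mathbb H),\tag{1}$$
*where $\kappa=\lim_{q\downarrow0}if(-iq)/q=\mathbb Ee^{-\xi_{e_r}}$.*

No moment, symmetry or scaling assumption is made. Without positive jumps, the welding is explicit.

**Corollary 2.** *Suppose $L$ has no positive jumps and is not monotone. Let $\Lambda(q)=\log\mathbb Ee^{qL_1}$ and $r>0$. Let $q_r>0$ solve $\Lambda(q_r)=r$, and put $A=\int_0^{q_r}(r-\Lambda)$. Then, for $q>0$,*
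$$\mathbb Ee^{-q\xi_{e_r}}=\frac{rq}{2A+2\operatorname{sgn}(q-q_r)\big(A\int_{q_r}^q(\Lambda-r)\big)^{1/2}}.$$

### Universality

**Theorem 3.** *Suppose $L_t/b(t)\Rightarrow L_1^*$ as $t\to\infty$. There is a nondecreasing function $V:(0,\infty)\to(0,\infty)$, regularly varying at infinity with index $\chi$, with the following properties.*

*(a) At every continuity point $y$ of $V$,*
$$\mathbb P(\xi_t\le y)\sim C_{\alpha,\rho}\,\frac{V(y)}{V(b(t))},$$
*where $C_{\alpha,\rho}\in(0,\infty)$ depends only on $(\alpha,\rho)$.*

*(b) For all $x,y\ge0$, not both zero,*
$$\mathbb P(x+ys+I_s\ge0\ \ \forall s\le t)\asymp \frac1{V(b(t))}=t^{-\theta+o(1)}.$$

*(c) If $\Psi(p)=c\Psi_*(p)(1+O(|p|^\varepsilon))$ near $0$ for some $c,\varepsilon>0$, or if $L$ is centred with finite variance, then $V(b(t))\sim c't^\theta$ with $c'>0$.*

Part (b) proves the conjecture in [BBT]. Part (a) sharpens [PS] even for stable processes. In discrete time we obtain the exponent, though not exact asymptotics.

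**Theorem 4.** *Let $S_n$ be a random walk with $S_n/b(n)\Rightarrow L^*_1$, and let $A_n=S_1+\dots+S_n$. Then*
$$\mathbb P(A_1\ge0,\dots,A_n\ge0)=n^{-\theta+o(1)}.$$

### Regular points

Let the initial velocity $u_0$ be a two-sided Lévy process with mean zero. Fix $t>0$ and put
$$L_a=a+tu_0(a),\qquad I_a=\int_0^aL_s\,ds\qquad(a\in\mathbb R).$$
By the Hopf–Cole formula, the regular points at time $t$ form, up to a countable set, the set $\mathcal C$ where $I$ equals its convex minorant [S2].

**Theorem 5.** *Suppose $L_a/b(a)\Rightarrow L^*_1$ as $a\downarrow0$. Then almost surely*
$$\dim_H\mathcal C=(1-2\theta)^+=\frac{\big((\alpha+2)\rho-1\big)^+}{1+\alpha\rho}.$$

For $\alpha>1$ the drift does not affect the hypothesis, so all centred stable and tempered stable data of such index are covered.

| Stable initial velocity | Dimension |
|---|---|
| no positive jumps | $1/\alpha$ (Bertoin's theorem) |
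| symmetric | $\alpha/(\alpha+2)$ |
| no negative jumps | $(1-2/\alpha^2)^+$ |

Both conjectured values therefore fail whenever a stable initial velocity has positive jumps. In the last row there is a transition at $\alpha=\sqrt2$.

The dimension can also depend on time. If $u_0(a)/a$ converges to a standard Cauchy law as $a\downarrow0$, the theorem applies with $\alpha=1$ and $\rho=\frac12+\frac1\pi\arctan\frac1t$.

### Method and tools

The starting point is the idea of [PS]: decompose the path at its crossings of a barrier, integrate against powers of the distance to the barrier, and evaluate the result through the Fourier transform of $I_t$. In [PS], self-similarity then produces a Mellin transform.

We observe that, for every Lévy process, these power potentials become powers of $\Phi$. The resulting identities say that a function holomorphic in $p$ on one side of the real line is holomorphic in $\Phi(p)$ on the other side. This is a welding.

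We use the standard theory of regular variation [BGT], the functional stable limit theorem, and Harris's inequality (events that increase with the increments are positively correlated). We also use the following facts on quasiconformal (qc) maps, from [LV, Chapters I, II, IV, V]. The ring $\{a<|\zeta|<b\}$ has modulus $\log(b/a)$.

- **(Q1)** A homeomorphism that is $K$-qc off a line is $K$-qc. Qc maps preserve null sets and $W^{1,2}_{\rm loc}$. A qc map that is conformal a.e. is conformal.
- **(Q2)** The $K$-qc maps of a domain omitting three fixed values form a normal family. Each limit is constant or $K$-qc.
- **(Q3)** A ring domain of zero capacity, that is, of infinite modulus, has a complementary component that is a point.
- **(Q4)** If $h$ is qc on a round annulus $\mathcal A$ centred at $0$, with pointwise dilatation $K$, then
$$|\operatorname{mod}h(\mathcal A)-\operatorname{mod}\mathcal A|\le\frac1{2\pi}\iint_{\mathcal A}\frac{K-1}{|\zeta|^2}.$$
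If $h$ is qc near $0$, $h(0)=0$, and this integral converges at $0$, then $|h(\zeta)|/|\zeta|$ has a limit in $(0,\infty)$ (Teichmüller–Wittich).

## 2. Uniqueness and continuity of weldings

Let $\psi$ be admissible and let $\Sigma$ be the zero set of $\operatorname{Re}\psi$. It is empty or a proper closed subgroup of $\mathbb R$, hence discrete. Thus $\operatorname{Re}\Phi$ is strictly increasing. Note also that $\Phi(-p)=-\overline{\Phi(p)}$.

**Lemma 6.** *We have $|p\psi(p)|\le C|\Phi(p)|$ for all real $p$, and $|\operatorname{Re}\Phi(p)|\ge c|p|$ for $|p|\ge1$.*

*Proof.* Let $\sigma^2$ be the Gaussian coefficient and $\Pi$ the Lévy measure. For $p>0$ put $Q(p)=r+\sigma^2p^2+\int(1\wedge p^2x^2)\,\Pi(dx)$. This function is positive and nondecreasing, and
$$\frac{\operatorname{Re}\Phi(p)}p=r+\frac{\sigma^2p^2}6+\int\Big(1-\frac{\sin px}{px}\Big)\Pi(dx)\ge cQ(p).$$
This gives the second claim.

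For $0\le u\le p$, the linear terms of the Lévy–Khintchine formula cancel in $\psi(u)-(u/p)\psi(p)$, so this difference is $O(Q(p))$. Integrating in $u$ gives
$$|\Phi(p)-p\psi(p)/2|\le CpQ(p)\le C'\operatorname{Re}\Phi(p).\qquad\square$$

**Proposition 7.** *(a) An admissible $\psi$ has at most one welding.*

*(b) Let $\psi_n$ and $\psi$ be admissible, with $\psi_n\to\psi$ locally uniformly. If each $\psi_n$ has a welding, then so does $\psi$, and $F_n\to F$ uniformly in the spherical metric.*

*Proof.* The map $p+iq\mapsto\Phi(p)+iq$ is $C^1$ with Jacobian $\operatorname{Re}\psi(p)$. By (Q1), a welding homeomorphism $F$ is therefore locally qc near $\mathbb R\setminus\Sigma$.

(a) Given two weldings, (Q1) shows that the homeomorphism $F_1\circ F_2^{-1}$ is conformal off a discrete set. It is therefore affine. It fixes $0$ and $-i$, so it is the identity.

(b) *A limit away from punctures.* Let $P=\Sigma\cup\{0,-i\}$. On $\mathbb C\setminus P$ the maps $F_n$ omit $0,-i,\infty$. Apply Montel's and Hurwitz's theorems to $f_n$ and $g_n$, and (Q2) near $\mathbb R\setminus P$. A subsequence converges locally uniformly on $\mathbb C\setminus P$ to a map $F$ that is constant or injective near each point. By connectedness, $F$ is either constant or everywhere locally injective.

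The image under $F_n$ of a small circle about $0$ separates $0$ from $\{-i,\infty\}$. So a constant limit would have to be $0$. By the same argument at $-i$, it would also have to be $-i$.

Hence $F$ is locally injective. As a limit of injective maps, it is then injective, by invariance of the local degree. The corresponding $f$ and $g$ are holomorphic, and $F$ is locally qc near $\mathbb R\setminus P$.

*Cutoff functions.* For each $e\in P\cup\{\infty\}$ we construct locally Lipschitz functions $\lambda_N$ on $\overline{\mathbb H}$ and $\overline\Omega$ that agree under the gluing $\Phi$. They will equal $1$ near $e$, vanish outside neighbourhoods shrinking to $e$, and have Dirichlet integrals tending to $0$.

Let $\ell(x)=\min(1,(x-1)^+)$. For $e=\infty$ take
$$\lambda_N(w)=\ell\big(N^{-1}\log|w|\big)\ \text{ on }\Omega,\qquad \lambda_N(p)=\ell\big(N^{-1}\log|\Phi(|p|)|\big)\ \text{ on }\mathbb H.$$
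The Dirichlet integral over $\Omega$ is $O(1/N)$. By Lemma 6, the one over $\mathbb H$ is at most $CN^{-2}\int_1^{Ce^{2N}}ds/s=O(1/N)$.

For $e=0$, replace $\log$ by $-\log$ and use $|\Phi(p)|\le C|p|$ near $0$. For $e=-i$, use the usual logarithmic cutoffs.

For $e\in\Sigma\setminus\{0\}$, the variable $e^{ieL_t}$ is deterministic, so $\psi(e+p)=\psi(e)+\psi(p)$. If $\psi(e)=0$, translate the construction at $0$. Otherwise $p+iq\mapsto\Phi(p)+iq\psi(e)$ is a $C^1$ diffeomorphism near $e$ that extends $\Phi$, and we use it to transplant the usual logarithmic cutoffs.

*Filling the punctures.* Dirichlet integrals are conformally invariant, and $F(\mathbb R\setminus P)$ is a null set. The functions $\lambda_N\circ F^{-1}$ therefore show that the image of a small punctured disc about $e\in P$ is a ring of zero capacity. One boundary component of this ring is a Jordan curve, so by (Q3) the other is a point.

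Thus $F$ extends continuously and injectively over $P$, and then by the same argument over $\infty$. The extension is a homeomorphism of the sphere.

The maps $F_n$ are homeomorphisms converging on small circles about each puncture. By the Jordan curve theorem they converge uniformly on the sphere. So $F$ fixes $0,-i,\infty$ and defines a welding. By (a), the whole sequence converges. $\square$

## 3. Proof of Theorem 1 and Corollary 2

In Steps 1–4 assume that $r>0$, that $\sigma>0$, and that $L$ has bounded jumps. Write $\xi=\xi_{e_r}$ and
$$T(y)=\mathbb P(\xi>y)\quad(y\in\mathbb R),\qquad W(p)=\frac{\mathbb Ee^{-ip\xi}}p .$$
Since $0\le\xi\le-\inf_{s\le e_r}L_s$, the variable $\xi$ has an exponential moment. The function $\Phi$ is entire.

Fix a small $\eta>0$. In the strip $|\operatorname{Im}p|\le\eta$,
$$\operatorname{Re}\frac{\Phi(p)}p\ge\frac r2+\frac{\sigma^2(\operatorname{Re}p)^2}6,\qquad|\psi(p)|\le C(1+|p|^2),\tag2$$
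and $W,W'=O(1/|p|)$ at infinity.

**Step 1: a crossing identity.** Fix $c>0$ and put
$$m(s)=\frac{I_s-c}s,\qquad Z_s=L_s-m(s).$$
Here $Z_s$ is the relative velocity with which $I$ crosses, at time $s$, the line through $(0,c)$ and $(s,I_s)$. We have $m'(s)=Z_s/s$ a.e. and $m(0+)=-\infty$.

Consider the open set
$$O=\{s\in(0,e_r):\ m(u)<m(s)\text{ for some }u\in(s,e_r]\}.$$
It is bounded away from $0$, because $m$ increases from $-\infty$ there. By Riesz's rising sun lemma, $m$ takes equal values at the two ends of each component of $O$. Hence $\int_Om'=0$.

The inequality $m(u)<m(s)$ is equivalent to $\int_s^u(L_v-L_s)\,dv<-(u-s)Z_s$. Given $L$ on $[0,s]$, the event $s\in O$ therefore has probability $e^{-rs}T(Z_s)$. Taking expectations,
$$\int_0^\infty e^{-rs}\,\mathbb E[Z_sT(Z_s)]\,\frac{ds}s=0.\tag3$$

To justify Fubini's theorem, note that time reversal gives $Z_s\overset d=(c+I_s)/s$. Also $\mathbb E|I_s/s|\le C(\sqrt s+s)$, and $T$ decays exponentially. So $\mathbb E[|Z_s|T(Z_s)]$ is $O(\sqrt s)$ at $0$ and $O(s)$ at infinity.

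**Step 2: power potentials.** From $I_s=\int_0^s(s-u)\,dL_u$ we get
$$e^{-rs}\,\mathbb Ee^{ipZ_s}=\exp\big(ipc/s-s\Phi(p)/p\big).$$
For $\operatorname{Im}p=\eta$ we have $\int T(y)e^{-ipy}dy=iW(p)$, and hence $\int yT(y)e^{-ipy}dy=-W'(p)$. By Parseval's formula, (3) becomes
$$\int_0^\infty\frac{ds}s\int_{\mathbb R+i\eta}W'(p)\,e^{ipc/s-s\Phi(p)/p}\,dp=0.$$

Multiply by $c^{n-1}$, where $n\ge1$ is an integer, and integrate over $c>0$. The triple integral converges absolutely by (2), and
$$\int_0^\infty\!\!\int_0^\infty c^{n-1}e^{ipc/s-s\Phi(p)/p}\,dc\,\frac{ds}s=\frac{(n-1)!^2}{(-i\Phi(p))^n}.$$
Thus $\int_{\mathbb R+i\eta}W'\Phi^{-n}dp=0$.

Put $D=W-r/\Phi$. The poles at $0$ cancel, so $D$ is holomorphic in the strip. Integrating by parts, and using $\int_{\mathbb R+i\eta}\Phi'\Phi^{-n-2}dp=0$, we obtain
$$\int_{\mathbb R+i\eta}\frac{D(p)\Phi'(p)}{\Phi(p)^{n+1}}\,dp=0\qquad(n\ge1).\tag4$$

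**Step 3: continuation to $\Omega$.** By (2), $\partial\Omega$ is a smooth Lipschitz graph. The function $d=D\circ\Phi^{-1}$ on this graph and its derivative are $O((1+|w|)^{-1/3})$. Define
$$G(\zeta)=\frac1{2\pi i}\int_{\partial\Omega}\frac{d(w)}{w-\zeta}\,dw=\frac1{2\pi i}\int_{\mathbb R}\frac{D(p)\Phi'(p)}{\Phi(p)-\zeta}\,dp .$$
By Plemelj's formula, $G$ has continuous boundary values from both sides, with jump $d$.

Moreover $G(\zeta)\to0$ uniformly as $\zeta\to\infty$. To see this, split off the arc $|\operatorname{Re}(w-\zeta)|\le1$ and subtract on it the value of $d$ at its centre. The bounds on $d$ and $d'$ give $G(\zeta)=O(|\zeta|^{-1/3}\log|\zeta|)$.

Since $\Phi'(0)=r>0$, indenting the contour above $p=0$ continues $G$ from below $\partial\Omega$ to a neighbourhood of $0$. By (4), all its derivatives at $0$ vanish. So $G$ is constant below $\partial\Omega$, and the constant is $0$. The boundary value from $\Omega$ is therefore $d$, which means that
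$$G(\Phi(p))+\frac r{\Phi(p)}=W(p)\qquad(p\in\mathbb R\setminus\{0\}).\tag5$$

**Step 4: univalence.** Glue $\overline{\mathbb H}$ to $\overline\Omega$ by $\Phi$. Since $\Phi$ is analytic with nonzero derivative on $\mathbb R$, this gives a Riemann surface $\mathcal S$ homeomorphic to the plane.

By (5), $W$ extends to a meromorphic function on $\mathcal S$, equal to $G(w)+r/w$ on $\Omega$. It has a single pole, which is simple, and it tends to $0$ at infinity. It is therefore proper over $\widehat{\mathbb C}\setminus\{0\}$ with degree one. In other words, it takes each nonzero value exactly once.

It has no zero. Otherwise a compact neighbourhood of that zero would account for all small nonzero values, forcing $W\equiv0$ near infinity.

Hence $\kappa/W$, with $\kappa=\mathbb Ee^{-\xi}$, maps $\mathcal S$ conformally onto $\mathbb C$. This is a welding, and it satisfies (1).

**Step 5: the general case.** Let $L$ be arbitrary and $r>0$. Form $L^n$ by deleting the jumps of size greater than $n$ and adding $B/n$, where $B$ is an independent Brownian motion. Then $L^n\to L$ locally uniformly a.s., so $\xi^n_{e_r}\to\xi_{e_r}$. The exponents converge locally uniformly.

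Proposition 7 now gives existence, uniqueness and (1). Letting $r\downarrow0$ and applying it again gives the case $r=0$. Finally, letting $p=-iq\to0$ in (1) gives the other expression for $\kappa$. $\square$

**Proof of Corollary 2.** Here $\psi(p)=r-\Lambda(ip)$ is holomorphic on $\mathbb H$. By the Wiener–Hopf factorization, its only zero there is the simple zero $-iq_r$ [B1, Ch. VII].

In the setting of Steps 1–4, consider the function equal to $\Phi$ on $\mathbb H$ and to $w$ on $\Omega$. It is holomorphic on $\mathcal S\cong\mathbb C$. It is proper, because $\Phi(p)\sim\sigma^2p^3/6$ in $\mathbb H$. It has exactly one critical point, which is simple. It is therefore a quadratic polynomial in $1/W$.

With $X(q)=q/\mathbb Ee^{-q\xi}$, this reads
$$\int_0^q(r-\Lambda)=rX(q)-cX(q)^2$$
for some constant $c$. The relation passes to the limit in Step 5. As $X$ increases from $0$ to $\infty$, comparing the maxima of the two sides gives $c=r^2/(4A)$. Solving for $X$ gives the formula. $\square$

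## 4. Proof of Theorem 3

Let $(f_r,g_r)$ be the welding of $r+\Psi$, with corresponding $\Phi_r$ and $\Omega_r$. Put $R_r(q)=if_r(-iq)$ and $\kappa(r)=\mathbb Ee^{-\xi_{e_r}}$. For $r>0$, Theorem 1 says
$$R_r(q)=\frac{\kappa(r)\,q}{\mathbb Ee^{-q\xi_{e_r}}}.\tag6$$

**Step 1: the function $V$.** By Proposition 7, $R_r\to R_0$ as $r\downarrow0$. The continuity theorem for Laplace transforms gives a nondecreasing $V$ such that
$$v(q):=\int_{[0,\infty)}e^{-qy}\,dV(y)=\frac q{R_0(q)},\qquad \frac{\mathbb P(\xi_{e_r}\le y)}{\kappa(r)}\longrightarrow V(y)\tag7$$
at continuity points. Koebe's growth theorem gives $R_0(q)\le Cq^2$ for $q\ge1$. So $v$ does not decay exponentially, and $V(y)>0$ for every $y>0$.

**Step 2: scaling.** For $\psi=\Psi_*$, the domain $\Omega_*$ is a sector. A comparison of arguments on its boundary shows that the welding is
$$f_*(p)=-i(ip)^{1+\chi},\qquad g_*(w)=i\big(-i(1+\alpha)w\big)^{1/(1+\alpha\rho)}.$$
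Indeed, $f_*(p)$ and $g_*(\Phi_*(p))$ both equal $p^{1+\chi}e^{i\pi\chi/2}$ for $p>0$, and the two images are complementary sectors. The Profeta–Simon exponent is thus the angle of a welding.

Put $m(s)=|\Psi(s)|$. The hypothesis implies that $m$ is regularly varying at $0$ with index $\alpha$, and that $\Psi(s\,\cdot)/m(s)\to\Psi_*$ locally uniformly as $s\to0$. The exponent $(r+\Psi(s\,\cdot))/m(s)$ has welding
$$\Big(\frac{f_r(s\,\cdot)}{R_r(s)},\ \frac{g_r(s\,m(s)\,\cdot)}{R_r(s)}\Big).\tag8$$
By Proposition 7, this converges to $(f_*,g_*)$ whenever $s\to0$ and $r/m(s)\to0$.

Taking $r=0$ shows that $R_0$ is regularly varying at $0$ with index $1+\chi$. By Karamata's theorem, $V$ is regularly varying at infinity with index $\chi$, and $v(s)\sim\Gamma(1+\chi)V(1/s)$.

**Step 3: comparing the killed and unkilled weldings.** Put $s_r=1/b(1/r)$, so that $m(s_r)\sim r$. We claim that
$$\lim_{M\to\infty}\ \limsup_{r\downarrow0}\ \Big|\log\frac{R_r(Ms_r)}{R_0(Ms_r)}\Big|=0.\tag9$$

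Take $M$ large and $Ms_r\le s\le1/M$. Potter's bounds give $r/m(s)\le CM^{-\alpha/2}$. So, as $M\to\infty$, the weldings (8) with parameters $r$ and $0$ both approach $(f_*,g_*)$, uniformly in this range.

The curves $\partial\Omega_0$ and $\partial\Omega_r$ differ by a horizontal displacement. Define an increasing homeomorphism $j$ of $\mathbb R$ by
$$j(\operatorname{Re}\Phi_0(p))=\operatorname{Re}\Phi_0(p)+rp\qquad(|p|\ge s_r),$$
with linear interpolation in between. Let $J(x+iy)=j(x)+iy$. Then $J(\Phi_0(p)+iq)=\Phi_r(p)+iq$ for $|p|\ge s_r$.

On the annulus $\mathcal A=\{R_0(Ms_r)\le|\zeta|\le R_0(1/M)\}$ define
$$h=f_r\circ f_0^{-1}\ \text{ on }f_0(\overline{\mathbb H}),\qquad h=g_r\circ J\circ g_0^{-1}\ \text{ on }g_0(\overline{\Omega}_0).$$

*The map $h$ is well defined.* Let $\mathcal A_s=\{R_0(s)\le|\zeta|\le R_0(2s)\}$. By (8), the points of $g_0^{-1}(\mathcal A_s)$ have the form
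$$\Phi_0(sp)+i\,s\,m(s)\,q,\qquad q\ge0,\quad c\le|p|+q\le C.\tag{10}$$
The map $J$ moves these points by at most $Crs$, which is $o(s\,m(s))$ as $M\to\infty$. If $|sp|<s_r$, then $|p|<1/M$ and $q\ge c/2$, so the image still lies in $\Omega_r$. At all other points, $J$ respects the two gluings. Hence $h$ is a well-defined qc embedding.

The same displacement bound and (8) give, uniformly as $M\to\infty$,
$$h(\zeta)=(1+o(1))\,\frac{R_r(s)}{R_0(s)}\,\zeta\qquad\text{for }|\zeta|=R_0(s).\tag{11}$$

*Its dilatation is small on average.* The dilatation $K$ equals $1$ on $f_0(\mathbb H)$ and $j'$ on $g_0(\Omega_0)$. At the point (10),
$$j'-1=\frac r{\operatorname{Re}\Psi(sp)}\ \text{ if }|sp|>s_r,\qquad j'-1=\frac{rs_r}{\operatorname{Re}\Phi_0(s_r)}\ \text{ if }|sp|<s_r.$$
Since $\operatorname{Re}\Psi\ge c|\Psi|$ near $0$, Potter's bounds give
$$K-1\le C\min\Big\{1,\Big(\frac{s_r}{s|p|}\Big)^{\alpha/2}\Big\}.$$

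Let $\delta=(s_r/s)^{1/2}$. Where $|p|\ge\delta$ we have $K-1\le C\delta^{\alpha/2}$. After division by $s\,m(s)$, the points with $|p|<\delta$ form a set of area $O(\delta)$ inside a fixed compact subset of $\Omega_*$. On that compact set, the rescaled maps $g_0$ in (8) have bounded derivatives. Therefore
$$\iint_{\mathcal A_s\cap\mathcal A}\frac{K-1}{|\zeta|^2}\le C(\delta^{\alpha/2}+\delta)\le C'\Big(\frac{s_r}s\Big)^{\alpha/4}.$$
Summing over $s=2^kMs_r$ bounds the integral over $\mathcal A$ by $CM^{-\alpha/4}$.

By (Q4) and (11),
$$\log\frac{R_r(1/M)}{R_r(Ms_r)}-\log\frac{R_0(1/M)}{R_0(Ms_r)}\longrightarrow0\qquad(M\to\infty),$$
uniformly over small $r$ with $2Ms_r\le1/M$. For fixed $M$ we have $R_r(1/M)\to R_0(1/M)$ as $r\downarrow0$. This proves (9).

**Step 4: proof of (a).** The functional $\xi_t$ is Skorokhod continuous at paths starting from $0$. So the functional limit theorem gives $s_r\xi_{e_r}\Rightarrow\xi^*_{e_1}$. By (6) and (7), for fixed $M$,
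$$\frac{R_r(Ms_r)}{R_0(Ms_r)}=\frac{\kappa(r)\,v(Ms_r)}{\mathbb Ee^{-Ms_r\xi_{e_r}}}\sim\frac{\kappa(r)\,v(s_r)}{M^\chi\,\mathbb Ee^{-M\xi^*_{e_1}}}\qquad(r\downarrow0).$$
In the last fraction, the numerator does not depend on $M$ and the denominator does not depend on $r$. So (9) forces both to converge to the same limit $c_*\in(0,\infty)$. The denominator shows that $c_*$ depends only on $(\alpha,\rho)$.

Returning to (7),
$$r\int_0^\infty e^{-rt}\,\mathbb P(\xi_t\le y)\,dt\sim\frac{c_*V(y)}{\Gamma(1+\chi)\,V(b(1/r))}.$$
The function $V\circ b$ is regularly varying with index $\theta\in(0,1)$. Karamata's Tauberian theorem and the monotone density theorem give (a), with
$$C_{\alpha,\rho}=\frac{c_*}{\Gamma(1+\chi)\Gamma(1-\theta)}.$$

**Step 5: proof of (b).** The survival probability increases with the initial position and velocity $(x,y)$.

Start from $(0,y')$ with $y'$ large. With positive probability the velocity stays above $\max(x,y)$ on $[0,1]$, so that the state at time $1$ dominates $(x,y)$. The Markov property and (a) give the upper bound.

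If $y>0$, the lower bound follows directly from (a). If $y=0$, choose $t_0>0$ so small that survival until $t_0$ has positive probability. Since $\rho>0$, we have $\mathbb P(L_{t_0}>y')>0$ for some $y'>0$. By Harris's inequality, both events occur together with positive probability. Now apply (a) from time $t_0$.

**Step 6: proof of (c).** Let $\mu(p)=\Phi_0(p)/\Phi_*(p)$ for $p>0$. In both cases, $\mu$ has a positive limit at $0$, $p\mu'(p)\to0$, and
$$\int_0^1\big(|p\mu'(p)|+|\operatorname{Im}\mu(p)|\big)\frac{dp}p<\infty.\tag{12}$$
This is immediate in the first case. In the second,
$$\mu(p)=\frac{\sigma^2}2+\int x^2k(px)\,\Pi(dx),\qquad k(u)=\frac3{u^3}\int_0^u(1-e^{iz}+iz)\,dz,$$
and (12) holds because $|k'(u)|+|\operatorname{Im}k(u)|/|u|$ is integrable on $\mathbb R$.

For small $w\ne0$, define $p>0$ by $|\Phi_*(p)|=|w|$, and put
$$\tilde J(w)=w\Big(\operatorname{Re}\mu(p)+i\operatorname{Im}\mu(p)\,\frac{\operatorname{Re}w}{\operatorname{Re}\Phi_*(p)}\Big).$$
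Then $\tilde J\circ\Phi_*=\Phi_0$ on the real line near $0$, and
$$D\tilde J=\operatorname{Re}\mu(p)\,\mathrm{Id}+O\big(|p\mu'(p)|+|\operatorname{Im}\mu(p)|\big).$$
So $\tilde J$ is a $C^1$ diffeomorphism near $0$.

The maps $f_0\circ f_*^{-1}$ and $g_0\circ\tilde J\circ g_*^{-1}$ therefore join to form a qc map near $0$. Since $g_*$ is a power map, (12) gives the Teichmüller–Wittich condition in (Q4). Hence $R_0(q)\sim c_1q^{1+\chi}$ and $V(y)\sim c_2y^\chi$. As $b(t)\sim c_3t^{1/\alpha}$, this proves (c). $\square$

## 5. Proof of Theorem 5

Here $\mathbb EL_1=1$, so $\xi_\infty<\infty$ a.s. and (1) holds with $r=0$. The hypothesis gives $\Psi(s\,\cdot)/|\Psi(s)|\to\Psi_*$ as $s\to\infty$. By (8) and Proposition 7, $R_0$ is regularly varying at infinity with index $1+\chi$. Karamata's theorem gives
$$U(y):=\mathbb P(\xi_\infty\le y)=y^{\chi+o(1)}\qquad(y\downarrow0).\tag{13}$$
We also have $b(\varepsilon)=\varepsilon^{1/\alpha+o(1)}$.

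The set $\mathcal C$ depends only on the increments of $L$, and shifts with them. It is therefore stationary, and by ergodicity its dimension is a.s. constant.

**Upper bound.** We follow the covering scheme of [Si2, MK, S2]. Let $\omega$ be the oscillation of $L$ on $[0,\varepsilon]$.

If $a\in\mathcal C\cap[0,\varepsilon]$, then $I$ has a global supporting line at $a$, with slope in $[L_{a-},L_a]$. It follows that, for all $s\ge0$,
$$\int_0^s(L_{\varepsilon+z}-L_\varepsilon)\,dz\ge-\omega(\varepsilon+s),\qquad\int_0^s(-L_{-z})\,dz\ge-\omega(\varepsilon+s).$$
The two integrals are independent copies of $(I_s)_{s\ge0}$, and they are independent of $\omega$.

Choose $K$ such that $\mathbb P(\inf_{[0,\varepsilon]}L\ge-Kb(\varepsilon))\ge1/2$ for small $\varepsilon$. On this event, a particle started from $(0,y+Kb(\varepsilon))$ survives until time $\varepsilon$. It then has position at least $y\varepsilon$ and velocity at least $y$. Hence
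$$\mathbb P\big(I_s\ge-y(\varepsilon+s)\ \ \forall s\ge0\big)\le2U(y+Kb(\varepsilon)).$$
By (13), for every $0<\gamma<\min(2\chi,\alpha)$,
$$\mathbb P(\mathcal C\cap[0,\varepsilon]\ne\emptyset)\le4\,\mathbb E\,U(\omega+Kb(\varepsilon))^2\le C\,\mathbb E(1\wedge\omega)^\gamma+Cb(\varepsilon)^\gamma .$$

Pruitt's maximal inequality [Pr] gives, for $y\le1$ and $\delta>0$,
$$\mathbb P(\omega>y)\le C\varepsilon\sup_{|p|\le2/y}|\Psi(p)|\le C_\delta\,\varepsilon\, y^{-\alpha-\delta}.$$
Thus $\mathbb E(1\wedge\omega)^\gamma\le C\varepsilon^{\gamma/(\alpha+\delta)}$. Since $\gamma$ and $\delta$ are arbitrary,
$$\mathbb P(\mathcal C\cap[0,\varepsilon]\neq\emptyset)\le\varepsilon^{\min(2\theta,1)-o(1)}.$$
Covering by dyadic intervals gives $\dim_H\mathcal C\le(1-2\theta)^+$.

**Lower bound.** Assume $2\theta<1$. For $y>0$ let
$$\mathcal C_y=\{a:\ I_z\ge I_a+L_a(z-a)-y|z-a|\ \text{ for all }z\in\mathbb R\}.$$
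The conditions for $z>a$ and for $z<a$ are independent, so $\mathbb P(a\in\mathcal C_y)=U(y)^2$.

If $a_n\in\mathcal C_{y_n}$ with $y_n\to0$ and $a_n\to a$, then $a\in\mathcal C$. Indeed, any limit point of the bounded sequence $L_{a_n}$ is the slope of a supporting line at $a$.

The Markov property and Harris's inequality give
$$U(y)\ge\mathbb P(\xi_s\le y)\;\mathbb P(L_s\ge b(s))\;U(b(s)).$$
The middle factor is bounded below as $s\to0$. By (13), for every $\delta>0$,
$$\mathbb P(\xi_s\le y)\le C_\delta\,U(y)\,s^{-\theta-\delta}\qquad(0<s\le1,\ y>0).$$

Let $0\le a<a'\le1$. Split the line at $a$, at $a'$ and at their midpoint. The increments on the four pieces are independent, so
$$\mathbb P(a,a'\in\mathcal C_y)\le U(y)^2\,\mathbb P(\xi_{(a'-a)/2}\le y)^2\le C\,U(y)^4\,(a'-a)^{-2\theta-2\delta}.$$

Consider the random measures $\nu_y(da)=U(y)^{-2}\mathbf 1_{\mathcal C_y\cap[0,1]}(a)\,da$. They have mean mass $1$. For each $0\le\gamma<1-2\theta$, the last estimate gives
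$$\sup_{y>0}\ \mathbb E\iint|a-a'|^{-\gamma}\,\nu_y(da)\,\nu_y(da')<\infty.$$

Apply the Paley–Zygmund and Markov inequalities, and then Fatou's lemma. With positive probability, there is a sequence $y_n\to0$ along which the masses are bounded below and the $\gamma$-energies are bounded above. A weak limit is a nonzero measure of finite $\gamma$-energy supported on $\mathcal C$.

By Frostman's criterion, $\dim_H\mathcal C\ge\gamma$ with positive probability, and hence almost surely. Let $\gamma\uparrow1-2\theta$. $\square$

## 6. Proof of Theorem 4

This argument needs only the two-sided estimate for the stable process, from [PS] or Theorem 3. Together with scaling, it gives
$$\mathbb P(\xi_t^*<1)\ge ct^{-\theta},\qquad \mathbb P(z+zs+I^*_s\ge0\ \ \forall s\le t)\le Cz^\chi t^{-\theta}\qquad(t,z\ge1).\tag{14}$$
Fix a large integer $M$. Below, $c$ and $C$ do not depend on $M$, and $n\ge n_0(M)$.

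**Lower bound.** Suppose $A_n\ge0$ and $S_n\ge b(n)$. By Harris's inequality, the conditional probability that $A\ge0$ on $[n,Mn]$ and $S_{Mn}\ge b(Mn)$ is at least
$$\mathbb P\big(kb(n)+A_k\ge0\ \ \forall k\le Mn\big)\;\mathbb P\big(S_{(M-1)n}\ge b(Mn)\big).$$
By the functional limit theorem and (14), this is at least $cM^{-\theta}$.

Survival until $n_0$ with $S_{n_0}\ge b(n_0)$ has positive probability, again by Harris's inequality. Iterating along $n=M^jn_0$ and then letting $M\to\infty$ gives the lower bound.

**Upper bound.** Put
$$N_n=\max\Big\{1,\ \frac{A_n}{nb(n)},\ \frac{S_n}{b(n)}\Big\}.$$
We claim that
$$\mathbb E\big[N_{Mn}^\chi;\ A\ge0\text{ on }[n,Mn]\ \big|\ S_1,\dots,S_n\big]\le CM^{-\theta}(\log M)\,N_n^\chi.\tag{15}$$
Since $N_n\ge1$ and $\mathbb EN_{n_0}^\chi<\infty$, iterating (15) and then letting $M\to\infty$ proves the upper bound.

Let $Y=\max_{0\le k\le(M-1)n}(S_{n+k}-S_n)/b(Mn)$. Then
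$$N_{Mn}\le1+2M^{-1/\alpha}N_n+Y.$$
By the standard moment bounds in a stable domain of attraction, the moments of $Y$ of any order below $\alpha$ are bounded uniformly in $n$ and $M$. As $\chi<\alpha$, this proves (15) when $N_n\ge M^{1/\alpha}$.

Otherwise $z=\lceil N_n\rceil$ takes finitely many values, and $N_{Mn}\le3+Y$. For each such $z$, the functional limit theorem and uniform integrability bound the upper limit of the left side of (15) by $\mathbb E[(3+Y^*)^\chi;\mathcal E]$, where
$$\mathcal E=\{z+zs+I^*_s\ge0\ \ \forall s\le M-1\},\qquad Y^*=M^{-1/\alpha}\sup_{s\le M-1}L_s^* .$$

Let $K\ge1$. A surviving particle with velocity at least $KM^{1/\alpha}$ survives for a further time $K^\alpha M$ with probability at least $\mathbb P(\xi^*_1\le1)>0$. By the strong Markov property and (14),
$$\mathbb P(\mathcal E,\ Y^*>K)\le Cz^\chi M^{-\theta}K^{-\chi}.$$
We also have $\mathbb P(Y^*>K)\le CK^{-\alpha}$.

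Integrate against $K^{\chi-1}dK$, using the first bound for $K\le M^{\theta/(\alpha-\chi)}$ and the second beyond. Together with $\mathbb P(\mathcal E)\le Cz^\chi M^{-\theta}$, this gives
$$\mathbb E[(3+Y^*)^\chi;\mathcal E]\le Cz^\chi M^{-\theta}\log M,$$
which proves (15). $\square$
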